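# A Wilson–Fisher Fixed Point of the Exact Functional Renormalisation Group Equation in Two Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-Gaussian fixed point of the untruncated Wetterich equation for a real scalar field on $\mathbb R^2$, with neither an ultraviolet nor a volume cutoff. It is Euclidean invariant, has anomalous dimension $\eta=1/4$, and yields the critical Ising field when the regulator is removed. The construction works for every smooth radial regulator of finite range which is maximal at zero momentum and has sufficiently small amplitude. The main step is a proof that such a regulator gives the Ising field a mass gap, although it is not ferromagnetic.

## 1 Introduction

A central use of the functional renormalisation group equation of Wetterich [Wet93] and Morris [Mor94] is the search for fixed points. The basic example is the Wilson–Fisher fixed point, which describes the Ising universality class. It has been computed in truncations, both in two dimensions [Mor95] and, very accurately, in three [BCD+19]. Such computations presuppose that the exact equation has this fixed point. To our knowledge, this has not been proved in any dimension.

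Ziebell [Zie21] derived the equation rigorously for regularised theories. He showed that his regularisation must break translation invariance, and left open whether the equation survives its removal. The extension [Zie25] needs an almost surely finite regulator term, which a stationary field in infinite volume does not provide. A fixed point is scale invariant and therefore tolerates no cutoff of either kind.

Non-Gaussian fixed points of other renormalisation group maps have been constructed for hierarchical models [Fel87], for long-range models [BMS03] and for fermions [GMR21]. Greenblatt [Gre24] obtained one for the continuous fermionic Polchinski equation. In these models the dimension of the field is prescribed through the propagator.

In this work we construct the Wilson–Fisher fixed point in two dimensions. We start from the critical Ising field [CGN15, CHI15] and add the regulator
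$$R_k(x)=\varepsilon k^{15/4}r(kx),\qquad\text{that is,}\qquad \hat R_k(p)=\varepsilon k^{7/4}\hat r(p/k). \tag{1}$$
Here $r\in C_c^\infty(\mathbb R^2)$ is radial and
$$\int r(x)|x|^{3/4}\,dx>0. \tag{2}$$
Condition (2) holds whenever $r\ne0$ and $\hat r\le\hat r(0)$, since the integral is a positive multiple of $\int(\hat r(0)-\hat r(p))|p|^{-11/4}dp$. For small $\varepsilon$, Theorem 7.2 provides an effective average action $\Gamma_k$ on $\mathbb R^2$ which solves
$$\partial_k\Gamma_k(\phi)=\tfrac12\operatorname{Tr}\Big\{\partial_kR_k\Big[(D^2_\phi\Gamma_k+R_k)^{-1}-(D^2_0\Gamma_k+R_k)^{-1}\Big]\Big\} \tag{3}$$
and satisfies $\Gamma_k(\phi)=\Gamma_1(k^{-1/8}\phi(\cdot/k))$. Equation (3) is the second formulation of Wetterich's equation in [Zie21].

Formally, this follows from the scale invariance of the Ising field. The difficulty is to show that the regulator actually regulates: the trace converges only if the modified theory has summable correlations. This is akin to excluding phase transitions in the constrained systems of block spin transformations, which can fail [EFS93, HK96]. The regulator is an antiferromagnetic interaction, so correlation inequalities and reflection positivity are unavailable. Its range is infinite in lattice units, so the results on weak finite-range perturbations of the Ising model [GGM12, OAI26] do not apply either.

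Section 2 collects the facts about Ising correlations and Grassmann integrals that we use. Section 3 replaces an arbitrary cluster of spins by a function of the free fermion, with a norm bound that is exponential in the size of the cluster. Section 4 estimates a massive fermion propagator. These are combined into a cluster expansion in Section 5. Section 6 takes the infinite volume limit and Section 7 derives the flow equation.

In outline, the argument runs as follows. We work on a large sphere, which restores Euclidean invariance in the limit as in [DDJ25]. We choose a unit of length much larger than the range of the regulator and much smaller than the correlation length. In this unit the regulator is a fermion mass $m$ plus a remainder of order $m^{11/10}$. The massive propagator has $L^1$ norm $m^{-1+o(1)}$, so a single-scale expansion converges. Spin correlations at large distance are treated by the same expansion in the presence of two disorder fields. Condition (2) gives the mass the sign for which this twisted problem has no zero mode.

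## 2 Preliminaries and Conventions

We may assume that $r$ is supported in the unit disc. Constants $c,C$ depend only on $r$.

Let $S$ be the sphere of large radius $N$, with geodesic distance $d$ and chordal distance $|x-y|$. We fix a base point $o$ and use the stereographic chart which is isometric at $o$.

We partition $S$ into **cells** of diameter at most $2$. Within distance $\sqrt N$ of $o$ they are the unit squares of the chart. Two cells are **adjacent** if their distance is at most $20$, and the partition is chosen so that each cell has at most $C$ adjacent cells. A **polymer** $A$ is a connected set of cells, and $|A|$ is their number. Two polymers are **compatible** if their distance exceeds $20$.

### 2.1 Ising Correlations

In a chart, a spinor is a complex function $u$. We use the real inner product $(u,v)=\operatorname{Re}\int\bar uv$ and the antisymmetric operator $Du=\overline{\bar\partial u}$. Its inverse is $Gf(z)=\pi^{-1}\int\overline{f(w)}(z-w)^{-1}d^2w$.

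Suppose that $u$ is holomorphic near $x$, changes sign around $x$, and satisfies $u=\beta(z-x)^{-1/2}+O(|z-x|^{1/2})$. We say that $u$ obeys the **spin condition** at $x$ if $\beta\in e^{i\pi/4}\mathbb R$, and the **disorder condition** if $\beta\in e^{-i\pi/4}\mathbb R$.

We use the continuum correlations of spins $\sigma$, disorders $\mu$ and the fermion, whose two real components we write as $\psi=(\psi_1,\psi_2)$. Their full plane versions are the limits in large discs, and are carried to $S$ by conformal covariance. They are rotation invariant on $S$. Signs are fixed by cuts which pair the spins. The following facts are proved in [CHI21, Sections 5 and 6] and [BIVW23, Theorem 1.1].

**(I1) Wick's rule.** For $|X|$ even, $\langle\sigma_X\rangle>0$, and $\langle\sigma_x\sigma_y\rangle=|x-y|^{-1/4}$. The functional $\langle\sigma_X\,\cdot\,\rangle/\langle\sigma_X\rangle$ on fermions is Gaussian. Its covariance $G_X$ inverts $D$ with spin conditions on $X$. For a pair $Y$ of disorders the same holds with disorder conditions, and we write $G^Y$. We choose the sign of the antiholomorphic fermion so that the two phases are assigned in this way.

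**(I2) Fusion.** Inside correlations, $|x-x'|^{1/4}\sigma_x\sigma_{x'}\to1$ as $x'\to x$. There are linear functionals $\zeta_y,\zeta_y'$ of $\psi$, given by integrals over a circle around $y$, such that $\mu_y=\zeta_y\sigma_y$ and $\sigma_y=\zeta'_y\mu_y$ whenever the circle encloses no other insertion. A derivative of $\sigma_y$ in $y$ equals $\sigma_y$ times a fermion bilinear integrated over two small circles around $y$.

**(I3) Bosonisation.** In a disc with wired boundary, the square of a correlation of evenly many spins and evenly many fermions is a correlation of the Dirichlet free field $\Phi$, whose covariance is $-\log|x-y|+O(1)$. Up to constant factors, a spin becomes ${:}\cos(\Phi/\sqrt2){:}$, and the holomorphic and antiholomorphic fermions become $\partial\Phi$ and $\bar\partial\Phi$.

A holomorphic spinor $u$ on $S\setminus X$ with spin conditions vanishes. Indeed, the residues of $u^2dz$ lie on one ray and sum to zero, so $u^2dz$ is a holomorphic differential on the sphere. We call this fact **uniqueness**.

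Put $\theta(z)=(z-a)^{1/2}(z-b)^{-1/2}$ and $n(z)=(z-a)^{-1/2}(z-b)^{-1/2}$. One checks with uniqueness that
$$G_{\{a,b\}}f(z)=\frac1{2\pi}\int\Big[\Big(\frac{\theta(z)}{\theta(w)}+\frac{\theta(w)}{\theta(z)}\Big)\frac{\overline{f(w)}}{z-w}-i|a-b|\,n(z)\overline{n(w)}f(w)\Big]d^2w .$$
For $|a-b|\le1$ and arguments at distance at least $2$ from $a$, this gives the kernel expansion
$$G_{\{a,b\}}-G=-\tfrac\pi2|a-b|\,G\,i\delta_a\,G+O(|a-b|^2). \tag{4}$$

The **Ising field** is the random distribution $\sigma$ whose moments have the densities $\langle\sigma_X\rangle$ [CGN15, CHI15]. We write $P$ for its law on the plane and $P_N$ for its law on $S$. The law $P$ is not Gaussian and is invariant under $\sigma\mapsto k^{1/8}\sigma(k\,\cdot)$.

### 2.2 Electrostatic Bounds

The next two lemmas are variants of Onsager's inequality and of the integral estimate that usually accompanies it, compare [JSW20].

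**Lemma 2.1.** *Let $x_1,\dots,x_n,z_1,\dots,z_p$ be the centres of disjoint open discs on $S$ with radii $\rho(x_i),\rho(z_j)\le1$. Then*
$$|\langle\sigma_{x_1}\cdots\sigma_{x_n}\psi(z_1)\cdots\psi(z_p)\rangle|\le C^{n+p}\prod_i\rho(x_i)^{-1/8}\prod_j\rho(z_j)^{-1/2}.$$

*Proof.* Project from a point outside all the discs. On each disc of half the radius the conformal factor is constant up to a bounded ratio. It therefore suffices to prove the bound for Euclidean discs of any radii in a large disc.

Apply (I3) and condition $\Phi$ on its values outside the discs. Each cosine becomes a variable bounded by $C\rho^{-1/4}$. Each derivative becomes $g_j/\rho(z_j)$, where $g_j$ is a first Fourier coefficient of $\Phi$ on the $j$-th circle. For a smooth function $f$, $|g_j(f)|^2$ is at most $C$ times the Dirichlet energy of $f$ in the $j$-th disc. The discs are disjoint, so the covariance matrix of $(g_j)$ has norm at most $C$. Hence $\mathbb E\prod|g_j|\le C^p\,\mathbb Ee^{c\sum|g_j|^2}\le C^p$. Now take the square root. ∎

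**Lemma 2.2.** *Assign $p$ points to cells, $p_c$ of them to the cell $c$, and let each range over the unit neighbourhood of its cell. Let $t_i$ be the distance from the $i$-th point to the nearest other one, and $\rho_i=\min(1,t_i/2)$. For $0\le s\le1/2$,*
$$\int\prod_i\rho_i^{-s}\le C^p\prod_c(p_c!)^{s/2}.$$

*Proof.* Put $\lambda_i=p_{c(i)}^{-1/2}$, so that $\rho_i^{-s}\le C\lambda_i^{-s}\big(1+(\lambda_i/t_i)^s1_{t_i<\lambda_i}\big)$. Expand the product. Fix the indices which contribute the second term, together with their nearest neighbours. The resulting graph is a forest apart from cycles of length two.

Integrate from the leaves. An edge starting at $i$ gives $C\lambda_i^2$. A cycle $\{i,j\}$ gives at most $C\max(\lambda_i,\lambda_j)^2$, and we count it as a choice made by the index with the larger $\lambda$. The index $i$ has at most $K_i$ choices, where $K_i$ counts the points assigned to $c(i)$ or to an adjacent cell. So the integral is at most $C^p\prod_i\lambda_i^{-s}K_i\lambda_i^2$. Finally, $\prod_iK_i\lambda_i^2\le\exp\sum_iK_i/p_{c(i)}\le C^p$. ∎

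In particular, on a fixed sphere all linear and quadratic functionals of $\sigma$ with bounded kernels have every exponential moment. Their exponential series may be integrated term by term.

### 2.3 Grassmann Integrals

Let $Qu(o)$ be the average of $u$, in the chart, against a smooth radial probability density supported in the disc of radius $1/2$. Extend $Q$ to all points by rotations. It is complex linear and reproduces holomorphic spinors. Hence the smoothed fermion $\Psi=Q\psi$ equals $\psi$ in any correlation with no other insertion within distance $1$.

A **Grassmann element** is a series $E=\sum_p\int\Psi(z_1)\cdots\Psi(z_p)\,E_p(dz)$, with component indices suppressed. Its norm is $\|E\|_h=\sum_ph^p|E_p|$, where $|E_p|$ is the total variation. This norm is submultiplicative.

A covariance has **Gram constant** $\gamma\ge1$ if $\mathcal C(z,w)=(a_z,b_w)$ with Hilbert space vectors of norm at most $\gamma$. Then $|\mathbb E_{\mathcal C}E|\le\|E\|_\gamma$. Away from the insertions, $QG_XQ^T$ and $QG^YQ^T$ have finite Gram constants.

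For $0<\kappa\le1$ put
$$\alpha=1+\sup_z\sum_ce^{\kappa d(z,c)}\sup_{w\in c}|\mathcal C(z,w)| .$$

**Lemma 2.3.** *There is a constant $C_0$ with the following property. Let $K_A$ be even Grassmann elements built from fields within distance $7$ of $A$, and put $[K_A]=e^{C_0|A|}\|K_A\|_{C_0\gamma}$. Suppose that*
$$\alpha\sup_c\sum_{A\ni c}[K_A]\le1/C_0 .$$
*Then $\Xi=\mathbb E_{\mathcal C}\sum_{\text{compatible families}}\prod_AK_A$ is nonzero, and $\log\Xi$ is an absolutely convergent series of truncated expectations.*

*The terms linear in a further activity $K'_{A_1}$, which need not be small, sum to at most $C[K'_{A_1}]$. Those among them that involve a polymer at distance more than $\varrho$ from $A_1$ sum to at most $Ce^{-\kappa\varrho}[K'_{A_1}]$. The terms bilinear in $K'_{A_1}$ and $K''_{A_2}$ sum to at most $C\alpha e^{-\kappa d(A_1,A_2)}[K'_{A_1}][K''_{A_2}]$.*

*Proof.* For each pair $e$ of equal or adjacent cells, introduce independent Grassmann variables with $\mathbb E\bar\vartheta_e\vartheta_e=1$. Let $\vartheta^A$ be the product of $\bar\vartheta_e\vartheta_e$ over the pairs meeting $A$. Nilpotency enforces compatibility, so $\Xi=\mathbb E\exp\sum_AK_A\vartheta^A$.

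We use the tree bound of [GK85, Les87], see also [GMR21]. It states that the truncated expectation of $n$ even monomials with $p$ fields in total is at most $\gamma^p\sum_T\prod_{\ell\in T}|\mathcal C_\ell|$. Here $T$ runs over the sets of $n-1$ disjoint pairs of fields which join the monomials into a tree.

There are $(n-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. A monomial with $p_i$ fields offers at most $p_i^{d_i}$ choices of legs, and $\sum_dp_i^d/(d-1)!\le e^{2p_i}$. This factor is absorbed in $C_0$. Summing from the leaves, each vertex other than the root costs $C\alpha\sup_c\sum_{A\ni c}[K_A]$, so the series is geometric. The weights $e^{\kappa d}$ and $e^{C_0|A|}$ give the decay. The series equals $\log\Xi$ by analyticity in a common factor multiplying all activities. ∎

## 3 A Theorem on Spins and Fermions

It is classical that products of spins are Gaussian functions of the fermion [Pal07]. We need a version for clusters of arbitrary shape, with quantitative bounds.

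Fix a polymer $A$ and write $d_A$ for the distance to it. We call $\{d_A\le3\}$ the **inner** region and $\{d_A\ge9\}$ the **outer** region. We use three kinds of data.

- A **reference** consists of an inner set $X_0$ and a set $Y_0\subset\{d_A=9\}$ with $|X_0\cup Y_0|\in\{0,2\}$. Its covariance is $G_0=G_{X_0\cup Y_0}$.
- An **inner insertion** is $\mathcal O=\sigma_XF_{\rm in}$, where $X$ is an inner set and $F_{\rm in}$ is a product of inner fermions. The set $X\triangle X_0$ is paired by cuts in the inner region.
- An **outer configuration** is an outer set $Y$ which can be turned into $Y_0$ by moving points and merging pairs along cuts in the outer region.

**Theorem 3.1.** *There is a Grassmann element $E[\mathcal O]$, built from fields in $\{5\le d_A\le6\}$, such that*
$$\langle\mathcal O\,\sigma_YF\rangle=\langle\sigma_{X_0}E[\mathcal O]\,\sigma_YF\rangle \tag{5}$$
*for every outer configuration $Y$ and every product $F$ of outer fermions. Suppose that $\mathcal O$ has $n$ points and that its fermions are at distance at least $1$ from its other points. Then, for $h\ge1$ and with $\rho$ as in Lemma 2.2,*
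$$\|E[\mathcal O]\|_h\le C^ne^{Ch^2|A|}\prod_{x\in X}\rho(x)^{-1/8}. \tag{6}$$

*Proof.* **Definition.** Let colons denote Wick ordering with respect to $G_0$, and put
$$T_p(z_1,\dots,z_p)=\langle\mathcal O\sigma_{Y_0}{:}\psi(z_1)\cdots\psi(z_p){:}\rangle/\langle\sigma_{X_0\cup Y_0}\rangle .$$
Outside the inner region, $T_p$ is holomorphic in each variable, also on the diagonals, and obeys the spin conditions on $Y_0$.

Choose $\chi$ with bounded gradient, equal to $1$ on $\{d_A\le5\}$ and to $0$ on $\{d_A\ge6\}$. Let $\omega=[\chi,D]$, a bounded pointwise map. In each variable $D(1-\chi)T_p=\omega T_p$, so uniqueness gives $(1-\chi)T_p=G_0\omega T_p$. Therefore, with signs depending only on $p$ and the parity of $\mathcal O$,
$$E[\mathcal O]=\sum_p\frac{\pm1}{p!}\int(\omega^{\otimes p}T_p)(z)\,{:}\psi(z_1)\cdots\psi(z_p){:}\,dz$$
satisfies (5) for $Y=Y_0$ and all fermions $F$ in $\{d_A>6\}$.

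When the other insertions are outer, correlations of the Wick-ordered product are holomorphic near the support of $\omega$. We may then replace $\psi$ by $\Psi$ and order with respect to $QG_0Q^T$. This makes $E[\mathcal O]$ a Grassmann element.

**The bound.** Assign the $z_j$ to cells; at most $C|A|$ cells occur. Expand the Wick product in $T_p$. By Lemmas 2.1 and 2.2, the integral of $|T_p|$ for a given assignment is at most
$$C^{n+p}|A|^{1/2}\prod_{x\in X}\rho(x)^{-1/8}\prod_c(p_c!)^{1/4}.$$
The power of $|A|$ comes from dividing by $\langle\sigma_{X_0\cup Y_0}\rangle$, since the reference points are at distance at most $C|A|$. If they are close to each other, their singular factors cancel against this denominator.

Undoing the Wick ordering of the $\Psi$'s produces Pfaffians of $QG_0Q^T$. The same two lemmas bound these pointwise by $C^p|A|^{1/4}\prod_c(p_c!)^{1/4}$. There are $p!/\prod p_c!$ assignments with given $(p_c)$. So each cell contributes $\sum_p(Ch)^p(p!)^{-1/2}\le e^{Ch^2}$, which proves (6).

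**The identity.** First let $\mathcal O=\sigma_X$ and $E=E[\sigma_X]$. Exchanging the roles of the two regions, construct an element $E'$ for $\sigma_Y$ from fields in $\{7\le d_A\le8\}$. For fermions $F$ in $\{6<d_A<7\}$, the defining properties of $E$ and $E'$ give
$$\Lambda(F):=\langle\sigma_{X_0}EF\sigma_Y\rangle=\langle\sigma_{X_0}EFE'\sigma_{Y_0}\rangle=\langle\sigma_XFE'\sigma_{Y_0}\rangle. \tag{7}$$
The series converge absolutely. Indeed, the correlations of the Wick products are Pfaffians with bounded entries, to which Hadamard's inequality applies.

The first expression in (7) defines $z\mapsto\Lambda(\psi(z)F)$ for $d_A(z)>6$, and the last defines it for $d_A(z)<7$. Together they give a spinor on $S$ with spin conditions on $X\cup Y$. Its only other singularities are poles at the points of $F$, with the residues prescribed by Wick's rule. By uniqueness and induction,
$$\Lambda(F)=c(Y)\langle\sigma_X\sigma_YF\rangle$$
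for a number $c(Y)$. By analytic continuation, this holds for the first expression when $F$ lies in $\{d_A>6\}$, and for the last when $F$ lies in $\{d_A<7\}$.

By (I2), a derivative in $y\in Y$ inserts the same fermion bilinear into $\langle\sigma_{X_0}E\sigma_Y\rangle$ and into $\langle\sigma_X\sigma_Y\rangle$. Hence $c(Y)$ is locally constant. By (I2) again, it is unchanged when a pair merges. So $c(Y)=c(Y_0)=1$.

For general $\mathcal O$ and $F$ in $\{6<d_A<7\}$, we now have
$$\langle\mathcal OF\sigma_Y\rangle=\langle\mathcal OFE'\sigma_{Y_0}\rangle=\langle\sigma_{X_0}E[\mathcal O]FE'\sigma_{Y_0}\rangle=\langle\sigma_{X_0}E[\mathcal O]F\sigma_Y\rangle .$$
Analytic continuation in the points of $F$ gives (5). ∎

Put $\mathfrak e(x)=\Psi_2(x)\Psi_1(x)$. This product is already Wick ordered with respect to $QGQ^T$, which vanishes on the diagonal by rotational symmetry. By Wick's rule, its correlation with two distant fermions is $G\,i\delta_x\,G$.

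**Corollary 3.2.** *Let $A$ be a single cell, $x\in A$, $|x-x'|\le1$, and let the reference be empty. In (5), $\sigma_x\sigma_{x'}$ may be represented by*
$$|x-x'|^{-1/4}\Big(1-\tfrac\pi2|x-x'|\,\mathfrak e(x)+E_{x,x'}\Big),\qquad\|E_{x,x'}\|_h\le e^{Ch^2}|x-x'|^2 .$$

*Proof.* Here $T_p=|x-x'|^{-1/4}\operatorname{Pf}(G_{\{x,x'\}}-G)$. By (4) and Hadamard's inequality, the Pfaffian is at most $|x-x'|^2C^pp^{p/4}$ for $p\ge4$. For $p=2$, the leading term of (4) produces the element of the inner insertion $-\frac\pi2|x-x'|\mathfrak e(x)$. By (5) we may use this insertion itself. The remaining terms are summed as in the proof of (6). ∎

## 4 A Massive Propagator

We now fix the unit of length. For a small number $m>0$ put
$$L=1/m,\qquad\delta=m^{1/10},\qquad R=R_{1/\delta},$$
and choose $\varepsilon$ so that $m=\frac\pi4\int R(x)|x|^{3/4}dx$. By (2), $\varepsilon$ is a positive constant times $m^{11/10}$, so every small $\varepsilon$ occurs. We have
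$$\sup|R|+\int|R||x|^{-1/4}\le Cm^{29/40},\qquad\int|R||x|^{7/4}\le Cm^{11/10}. \tag{8}$$
On $S$ we use the kernel $R(|x-x'|)$. Integrals of functions of the chordal distance equal their planar counterparts, so $m$ and (8) are unchanged. We assume $N\ge L^2$.

Let $Y$ be empty or a pair $\{y_1,y_2\}$ at distance at least $10L$. We call its points **vortices** and put $G^\emptyset=G$. Define
$$\Omega=S\setminus\bigcup_{y\in Y}B(y,L),\qquad g=1_\Omega,\qquad q=m\int_\Omega\mathfrak e .$$

**Lemma 4.1.** *For small $m$, the expectation of $e^q$ with covariance $QG^YQ^T$ is nonzero. Weighting by $e^q$ and normalising gives the Gaussian expectation with covariance*
$$\mathcal C=Q\,(D-miQ^TgQ)^{-1}Q^T .$$
*On the points at distance at least $L/3$ from $Y$, and with $\kappa=cm$,*
$$\gamma\le C(\log L)^{1/4},\qquad\alpha\le CL(\log L)^{1/2}.$$
*Let $N\to\infty$ and, if $Y\neq\emptyset$, let $y_1=o$ and $d(y_1,y_2)\to\infty$. Then $\mathcal C$ converges locally uniformly, and the limit does not depend on the direction of $y_2$.*

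*Proof.* All norms are $L^2$ norms. Let $u$ be locally $H^1$ off $Y$, holomorphic in the punctured discs $B(y,L/8)$, and subject to the disorder conditions. We first show that
$$\|u\|\le C\|gQu\|+CL\|Du\|. \tag{9}$$

Let $\chi$ vanish on the discs $B(y,2L)$ and equal $1$ outside the discs $B(y,3L)$, with $|\nabla\chi|\le C/L$. Poincaré's inequality and Lichnerowicz's formula give $\|v-Qv\|\le C\|Dv\|+CN^{-1}\|v\|$. With $v=\chi u$ we obtain
$$\|\chi u\|\le\|gQu\|+C\|Du\|+CL^{-1}\|u\|.$$

Next let $\chi'$ equal $1$ on $B(y,3L)$ and be supported in $B(y,4L)$. The function $(z-y)^{1/2}\chi'u$ is single valued and holomorphic near $y$. Its $\bar\partial$-derivative is supported where $|z-y|$ is comparable to $L$. Cauchy's formula therefore gives
$$\|\chi'u\|\le CL\|D(\chi'u)\|\le CL\|Du\|+C\|\chi u\|.$$
Adding the two bounds and absorbing $CL^{-1}\|u\|$ proves (9).

Stokes' theorem applied to $u^2$, together with the disorder conditions, gives
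$$(-iu,Du)=-\tfrac\pi2\sum_y\operatorname{Im}\beta_y^2=\tfrac\pi2\sum_y|\beta_y|^2\ge0 .$$
Suppose that $(D-miQ^TgQ)u=f$. Pairing with $-iu$ yields $m\|gQu\|^2\le\|u\|\|f\|$. This is the step which needs $m>0$. Also $\|Du\|\le\|f\|+Cm\|gQu\|$, so (9) implies
$$\|u\|\le CL\|f\|. \tag{10}$$

By the Fredholm alternative, the equation is solvable for every $f$ vanishing on the discs $B(y,L/8)$. Moreover, the determinant of $1-migQG^YQ^Tg$ is nonzero. This determinant is the square of the expectation of $e^q$, and the formula for $\mathcal C$ is the usual Gaussian change of covariance.

Let $w$ be at distance at least $L/3$ from $Y$. Choose a function $\varphi$ with bounded gradient which is constant on the discs $B(y,L/8)$ and within $CL$ of $d(\cdot,w)$. Conjugating the operator by $e^{2\kappa\varphi}$ changes it by an operator of norm at most $C\kappa$. So for $\kappa=cm$, (10) also holds with the weight $e^{2\kappa d(\cdot,w)}$. This is the Combes–Thomas argument.

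Let $u_w$ be the solution for $f=Q^T\delta_w$. Let $v_w$ be $GQ^T\delta_w$, cut off smoothly to $B(w,L/8)$. Since $|G(z,w)|\le C/|z-w|$, we have $\|v_w\|\le C\sqrt{\log L}$. The difference $u_w-v_w$ solves the equation with a source of norm at most $Cm\sqrt{\log L}$, supported near $w$. Hence
$$\|e^{2\kappa d(\cdot,w)}u_w\|\le C\sqrt{\log L}. \tag{11}$$
Now $\mathcal C(z,w)=(Q^T\delta_z,u_w)$, which gives the Gram constant after rescaling the two vectors. Antisymmetry of $\mathcal C$, (11) and the Cauchy–Schwarz inequality give the bound on $\alpha$.

By (11), every weak limit point of $u_w$ is an $L^2$ solution of the planar equation with at most one vortex. The proof of (10) applies in the plane, so this solution is unique. The kernels $\mathcal C$ are equicontinuous, and the convergence follows. ∎

## 5 A Cluster Expansion

For $U\subset S$ put
$$H_U=\tfrac12\int_U\int_SR(|x-x'|)\big(\sigma_x\sigma_{x'}-|x-x'|^{-1/4}\big)\,dx'\,dx .$$
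We call the pair $(x,x')$ a **dipole** based at $x$. Its cut is the short segment between its points. A **spin functional** in a ball $B$ is the even or the odd part of
$$e^{\sigma(J)}\int p(x_1,\dots,x_n)\,\sigma_{x_1}\cdots\sigma_{x_n}\,dx,$$
where $J$ and $p$ are bounded and supported in $B$ and $B^n$.

Let $Z_\emptyset=\langle\mu_Ye^{-H_\Omega}\rangle$. All functionals $\zeta_y,\zeta_y'$ are taken on circles of radius $L/2$.

We modify $Z_\emptyset$ on one or two **islands**. An island $M_j$ is the set of cells meeting a ball $B_j$, and two islands are required to be compatible. If $Y\ne\emptyset$, we require $B_j\supset B(y_j,L+2)$, and that the other vortex is at distance more than $L$ from $M_j$.

On $M_j$ we consider an insertion $\mathcal O_j=F_je^{-H_{U_j}}$ with $U_j\subset M_j$. The factor $F_j$ is of one of two types:

- a spin functional in $B_j$;
- a product of one or two disorders $\mu_y=\zeta_y\sigma_y$, whose discs $B(y,L)$ are disjoint, contained in $B_j$ and disjoint from $U_j$.

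The number of spins in $F_j$ must be even if $Y=\emptyset$, and odd otherwise. For $I\subset\{1,2\}$, let $Z_I$ be obtained from $Z_\emptyset$ by substituting, for each $j\in I$, the insertion $\mathcal O_j$ for the vortex in $M_j$ and the dipoles based in $M_j$.

From now on, $C'$ denotes constants that may depend on $m$, the radii of the $B_j$, the degrees $n$, and bounds on $J$ and $p$. They do not depend on $N$ or on the positions of the islands.

**Theorem 5.1.** *For small $m$ we have $Z_\emptyset\ne0$, and the following hold.*

1. *$|Z_1/Z_\emptyset|\le C'$.*
2. *If $F_1,F_2$ are spin functionals, then $|Z_{12}/Z_\emptyset-Z_1Z_2/Z_\emptyset^2|\le C'e^{-\kappa d(B_1,B_2)}$.*
3. *If $\mathcal O_1$ is fixed in the chart, then $Z_1/Z_\emptyset$ converges in the limit described in Lemma 4.1. For $Y\ne\emptyset$ this is meant up to sign, and the limit does not depend on the direction of $y_2$.*

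*Proof.* **Polymers.** Write $e^{-H_c}=1+(e^{-H_c}-1)$ for the dipoles based in each cell $c$, leaving aside the islands indexed by $I$. Expand the product. Group the selected cells and those islands into connected components. This writes $Z_I$ as a sum over compatible families of polymers. A polymer which contains one of these islands is called **marked**.

Expand the exponentials, and apply Theorem 3.1 to one polymer $A$ after another. The set $X_0$ consists of the vortices in the islands which mark $A$. All other vortices are outer.

- If both vortices can be joined in the outer region, or if there are no outer vortices, take $Y_0=\emptyset$.
- Otherwise obtain $Y_0$ by moving each outer vortex, within the outer region, to a point with $d_A=9$.

Everything belonging to the other polymers is outer. Its spins can be merged along their cuts, leaving only the vortices. So Theorem 3.1 applies, and the element $E_A$ which replaces $A$ does not depend on the other polymers.

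After these replacements, the only spins left are at the vortices. At a vortex in a marked polymer we write $\sigma_y=\zeta'_y\mu_y$ and include $\zeta_y'$ in $E_A$. Thus $Z_I/\langle\mu_Y\rangle$ is the expectation of $\sum\prod E_A$ with covariance $QG^YQ^T$. All fields are at distance at least $L/3$ from $Y$.

**Activities.** Let $h=C_0\gamma$. Then $h^2\le C\sqrt{\log L}$, so $e^{Ch^2}=m^{-o(1)}$ as $m\to0$. By (6), (8) and Lemma 2.2, a cell with $j\ge1$ dipoles contributes at most
$$e^{Ch^2}(Cm^{29/40})^j\,((2j)!)^{1/16}/j!\,.$$
Summing over $j$ gives
$$\|E_A\|_h\le(m^{29/40-o(1)})^{|A|}$$
for unmarked $A$. The series on an island converge for the same reason. Hence a marked polymer obeys this bound with an additional factor $C'$. The bounds are finite for every $h$, which justifies the interchanges of sums and integrals.

If $A$ is a single cell $c$, the reference is empty and we use Corollary 3.2 for the term with one dipole. Let $q_c=m\int_{c\cap\Omega}\mathfrak e$. The definition of $m$ and (8) give
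$$\|E_c-q_c\|_h\le m^{11/10-o(1)}+m^{29/20-o(1)}. \tag{12}$$

**Extracting the mass.** Insert $1=e^q\prod_ce^{-q_c}$. Absorb $e^q$ into the covariance by Lemma 4.1. Write $e^{-q_c}=1+(e^{-q_c}-1)$, expand, and group into connected components once more. Up to a nonzero factor independent of $I$,
$$Z_I=\mathbb E_{\mathcal C}\sum_{\text{compatible families}}\prod_AK_A .$$

For a single cell, $K_c=(1+E_c)e^{-q_c}-1$. Since $\|q_c\|_h\le Cmh^2$, (12) gives $\|K_c\|_h\le m^{11/10-o(1)}$. For larger polymers the previous bounds persist, because a component can be built in at most $C^{|A|}$ ways. At most $C^n$ polymers of size $n$ contain a given cell. Therefore the unmarked activities satisfy
$$\alpha\sup_c\sum_{A\ni c}[K_A]\le m^{-1-o(1)}\big(m^{11/10}+m^{29/20}\big),$$
which tends to zero with $m$. Lemma 2.3 applies and gives $Z_\emptyset\neq0$.

**Marked polymers.** Introduce parameters $t_j$ with $t_j^2=0$, commuting or anticommuting according to the fermionic parity of the marked activities. Multiply each marked activity by the parameters of its islands. The resulting polymer sum is $\sum_It_IZ_I$, with the convention $t_{12}=t_1t_2$ and up to a sign when both parameters anticommute. The quantities in 1 and 2 are the coefficients of $t_1$ and $t_1t_2$ in its logarithm.

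Marked activities decay exponentially in $|A|$, and a polymer containing both islands has $|A|\ge c\,d(B_1,B_2)$. So 1 and 2 follow from Lemma 2.3.

For 3, Lemma 2.3 allows us to restrict the series, with a uniformly small error, to finitely many terms involving polymers near $o$. For such a polymer, a distant $y_2$ lies in the unbounded part of the outer region. The reference and the nearby cuts can therefore be chosen independently of $y_2$. The activities converge by dominated convergence, and $\mathcal C$ converges by Lemma 4.1. ∎

## 6 The Infinite Volume Limit

Let $\nu_N$ be the probability measure proportional to $e^{-H_S}P_N$.

**Theorem 6.1.** *For small $m$, the measures $\nu_N$ converge to an even, Euclidean invariant probability measure $\nu$ on $\mathcal S'(\mathbb R^2)$. The expectations of all spin functionals converge. Let $F_1,F_2$ be spin functionals in balls at distance $\ell$.*

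1. *If both are even, then $|\nu_N(F_1F_2)-\nu_N(F_1)\nu_N(F_2)|\le C'e^{-\kappa\ell}$, uniformly in $N$.*
2. *If both are odd, then $|\nu(F_1F_2)|\le C'e^{-\kappa\ell/2}$.*

*Proof.* Theorem 5.1 with $Y=\emptyset$ gives the convergence of expectations, their uniform boundedness and statement 1. Laplace transforms converge, and so do characteristic functions.

The limit is Euclidean invariant, because rotations of $S$ converge locally to Euclidean motions. Its second moments are bounded uniformly on unit balls. By Minlos' theorem it is a measure on $\mathcal S'$.

For statement 2, put vortices $y_1,y_2$ at the centres of the two balls and enlarge the balls as needed. We may assume that $\ell$ is large. Then $Z_1=Z_2=0$, since each contains a single fermion. Put
$$a_N(s)=\frac{|\langle\mu_Ye^{-H_\Omega}\rangle|}{\langle e^{-H_S}\rangle},\qquad s=d(y_1,y_2).$$
By rotation invariance this depends only on $s$ and $N$. Theorem 5.1 gives $a_N(s)>0$ and
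$$|\nu_N(F_1F_2)|\le C'e^{-\kappa s}a_N(s).$$
It remains to show that $a_N$ grows more slowly than any exponential.

For $10L\le s\le10L+1$, place both disorders on a single island of the untwisted theory. Part 1 of Theorem 5.1 gives $a_N(s)\le C'$.

Moving $y_1$ and its disc by a unit vector $e$ is an insertion on the island around $y_1$. If $y_2$ lies in the direction $-e$ at distance $s$, then $|Z_1/Z_\emptyset|=a_N(s+1)/a_N(s)$. If $y_2$ lies in the direction $e$ at distance $s+1$, then $|Z_1/Z_\emptyset|$ is the reciprocal of this ratio.

By part 1 these ratios are bounded. By part 3 they have the same limit as $s\to\infty$ with $N\ge s^2$. Their product is $1$, so the limit is $1$. Hence $\limsup_Na_N(s)\le C'e^{\kappa s/2}$. ∎

We also need a lower bound on the fluctuations of $\nu$, and its behaviour at short distances. Let $B_s$ be the square of side $s$ centred at the origin, and put $\|f\|_\nu^2=\nu(\sigma(f)^2)$.

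**Lemma 6.2.**

1. *For $s\le1$ there is a probability measure $b_s$ on $B_s$ such that $|b_s(f)|\le C's^{-15/8}\|f\|_\nu$ for all $f\in C_c^\infty$.*
2. *The total variation distance between $\nu$ and $P$, restricted to $B_t$, tends to zero as $t\to0$.*

*Proof.* Consider the critical Ising model on $a\mathbb Z^2$, with spins normalised by a constant times $a^{-1/8}$. Let $\tilde\nu$ be its law weighted by $e^{-H_S}$, with $H_S$ written in the chart and restricted to a large disc.

By the Ginibre and Griffiths inequalities and the one-arm estimate of [DHN11], lattice spin correlations obey the bound of Lemma 2.1. This holds for every boundary condition, provided that the discs avoid the boundary. So by [CGN15] and Lemma 2.2 we recover $\nu$, with its moments, by letting $a\to0$, then enlarging the disc, and then letting $N\to\infty$. All estimates below are understood in this limit.

Condition on the spins $\tau$ outside $B_s$, and let $P^\tau$ be the unweighted conditional law. The weighted one is $\tilde\nu^\tau\propto e^{-V}P^\tau$. Here $V$ is the quadratic form of the spins in $B_s$ plus their coupling to the field $R*\tau$.

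Call $\tau$ **good** if $|R*\tau|\le K$ on $B_s$. The kernel $R$ is smooth. By Theorem 6.1 and Sobolev's inequality, $\tau$ is therefore good with probability at least $1-C'/K^2$. Let $\mathfrak m=\sigma(1_{B_s})$. For good $\tau$, the correlation bound and Lemma 2.2 give
$$P^\tau(e^{2|V|})\le C'_K,\qquad P^\tau(V^2)\le C'_Ks^{15/4},\qquad P^\tau(\mathfrak m^4)\le Cs^{15/2}. \tag{13}$$

The random cluster measure of $P^\tau$ is the wired measure conditioned on a decreasing event, so it is dominated by the wired measure. By [DHN11], it has a dual circuit in $B_s\setminus B_{s/2}$ with probability at least $c$. Inside the outermost such circuit, the spins have free boundary conditions and are independent of the outside. Griffiths' inequality and the two-point bound of [DHN11] then give $\operatorname{Var}_{P^\tau}\mathfrak m\ge cs^{15/4}$.

Fix $K$ so that good $\tau$ have probability at least $1/2$, and define
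$$\Theta=1_{\rm good}\,(\mathfrak m-P^\tau\mathfrak m)\,\frac{dP^\tau}{d\tilde\nu^\tau}.$$
By (13), $\tilde\nu(\Theta^2)\le C's^{15/4}$. Moreover,
$$\tilde\nu(\Theta\,\sigma(f))=\tilde\nu\big(1_{\rm good}\operatorname{Cov}_{P^\tau}(\mathfrak m,\sigma(f))\big).$$
By the FKG inequality for $P^\tau$, the right side is a positive measure on $B_s$ applied to $f$. Its mass is at least $cs^{15/4}$. Normalise it, apply the Cauchy–Schwarz inequality and take a weak limit point. This proves statement 1.

For statement 2, (13) shows that $\tilde\nu^\tau$ and $P^\tau$ are within $C'_Ks^{15/8}$ in total variation for good $\tau$. Couple the random cluster measures of $P^\tau$ and of the full plane model below the wired one, exploring from the boundary. Inside the first dual circuit of the wired configuration, the two spin configurations can be taken equal. By [DHN11], such a circuit surrounds $B_t$ with probability tending to $1$ as $t/s\to0$. Now let $t\to0$, $s\to0$ and $K\to\infty$, in this order. ∎

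**Corollary 6.3.** *The two-point function of $\nu$ has a real analytic, bounded and strictly positive Fourier transform $\hat G_\nu$. The dual norm $\|\xi\|_*^2=\int|\hat\xi|^2/\hat G_\nu$ is continuous on $\mathcal S$.*

*Proof.* Analyticity follows from the exponential decay in Theorem 6.1. Boundedness follows by applying that decay to test functions $e^{ipx}f(x)$, which have a common supremum norm.

By duality, Lemma 6.2 gives $\|b_s\|_*^2\le C's^{-15/4}$. Since $|\hat b_s(p)|\ge c$ for $|p|\le1/s$, we obtain
$$\int_{|p|\le1/s}\frac{dp}{\hat G_\nu(p)}\le C's^{-15/4}.$$
This proves continuity on $\mathcal S$. At a zero $p_0$ we would have $\hat G_\nu(p)\le C'|p-p_0|^2$, and the integral would diverge. ∎

## 7 The Functional Renormalisation Group Equation

For every $k>0$, let $\nu_{k,N}$ be proportional to $e^{-\frac12(\sigma,R_k\sigma)}P_N$. The dilation $\sigma\mapsto\lambda^{1/8}\sigma(\lambda\,\cdot)$ maps $\nu_{k,N}$ to $\nu_{\lambda k,N/\lambda}$, and $\nu_{1/\delta,N}=\nu_N$. So the limits $\nu_k$ exist for all $k$ and are dilates of each other. The results of Section 6 hold for them, locally uniformly in $k$.

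For $J\in C_c^\infty$ and $\phi\in\mathcal S$ define
$$W_k(J)=\log\nu_k(e^{\sigma(J)}),\qquad W_k^c(\phi)=\sup_{J\in C_c^\infty}[\phi(J)-W_k(J)],$$
$$\Gamma_k(\phi)=W_k^c(\phi)-\tfrac12(\phi,R_k\phi).$$
We consider the **effective average action** $\Gamma_k$ on the set $\mathcal D_k=\{D_JW_k:J\in C_c^\infty\}$ of fields produced by sources.

**Lemma 7.1.** *Every $\phi=D_JW_k$ is smooth and decays exponentially together with all its derivatives. For $\xi\in\mathcal S$ with $\|\xi\|_*$ small, where the norm is that of $\nu_k$,*
$$0\le W_k^c(\phi+\xi)-W_k^c(\phi)-\xi(J)\le C_J\|\xi\|_*^2. \tag{14}$$
*In particular, $W_k^c$ is differentiable at $\phi$ with derivative $J$, and $J\mapsto D_JW_k$ is injective.*

*Proof.* We suppress $k$ and put $Z=e^{W(J)}$, so that $\phi(f)=\nu(\sigma(f)e^{\sigma(J)})/Z$. By translation invariance, derivatives of $\phi$ can be moved onto $J$. Part 2 of Theorem 6.1 then bounds every derivative of $\phi$, tested against a bounded function in the unit ball around $x$, by $C_Je^{-c'|x|}$ with some $c'>0$. The first claim follows.

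For $f\in C_c^\infty$ put $b=\phi(f)$ and $\Delta(f)=W(J+f)-W(J)-b\ge0$. Let $\Upsilon(x)=e^x-1-x$, a nonnegative convex function. Since $\nu$ is even,
$$Z(e^\Delta-1)=\nu\big(e^{\sigma(J)}\Upsilon(\sigma(f)-b)\big)\ge\nu\big(e^{-|\sigma(J)|}\Upsilon(\sigma(f)-b)\big)\ge\nu\big(e^{-|\sigma(J)|}\big)\Upsilon(-b).$$
So $\Delta\le1$ implies $b^2\le C_J\Delta$. Because $\cosh''\ge1$, we also have
$$Ze^{b+\Delta}=\nu(\cosh\sigma(J+f))\ge Z(1+b)+\tfrac12\|f\|_\nu^2 .$$
Together these give $\|f\|_\nu^2\le C_J\Delta(f)$ whenever $\Delta(f)\le1$. By convexity along rays, $\Delta(f)\ge c_J\min(\|f\|_\nu^2,\|f\|_\nu)$ for all $f$.

The middle expression in (14) equals $\sup_f[\xi(f)-\Delta(f)]$, and $\xi(f)\le\|\xi\|_*\|f\|_\nu$. This proves (14). By Corollary 6.3, $\|\cdot\|_*$ is continuous on $\mathcal S$, which gives the last statement. ∎

Lemma 7.1 is the quantum equation of motion $D_\phi\Gamma_k+R_k\phi=J$. The map $D\Gamma_k+R_k$ is thus inverse to $DW_k$. Differentiating along $\mathcal D_k$ identifies the full propagator, as in [Zie21]:
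$$(D_\phi^2\Gamma_k+R_k)^{-1}=D_J^2W_k .$$

We fix a smooth, compactly supported, $\mathbb Z^2$-periodic partition of unity $(\chi_j)$ and understand traces as $\operatorname{Tr}T=\sum_j\operatorname{Tr}(\chi_jT)$.

**Theorem 7.2 (The Wilson–Fisher fixed point).** *Let $r\in C_c^\infty(\mathbb R^2)$ be radial and satisfy (2). There is $\varepsilon_0>0$ such that the following hold for $0<\varepsilon<\varepsilon_0$ and the regulator (1).*

1. *The measures $\nu_k$ exist on $\mathcal S'(\mathbb R^2)$ and are Euclidean invariant. Their correlations decay exponentially in the sense of Theorem 6.1. The propagator $(D_0^2\Gamma_k+R_k)^{-1}$ is a bounded, strictly positive and real analytic function of the momentum.*
2. *For every $k>0$ and $\phi\in\mathcal D_k$, the derivative $\partial_k\Gamma_k(\phi)$ at fixed $\phi$ exists and Wetterich's equation (3) holds. The trace converges absolutely.*
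3. *With $\Gamma_*=\Gamma_1$ we have $\Gamma_k(\phi)=\Gamma_*(k^{-1/8}\phi(\cdot/k))$. On $\mathcal D_1$, the functional $\Gamma_*$ solves the fixed point equation*
$$-D_\phi\Gamma_*\Big[\big(\tfrac\eta2+x\cdot\nabla\big)\phi\Big]=\tfrac12\operatorname{Tr}\Big\{\dot R\Big[(D^2_\phi\Gamma_*+R_1)^{-1}-(D^2_0\Gamma_*+R_1)^{-1}\Big]\Big\}$$
*with $\eta=1/4$. Here $\dot R$ is multiplication by $(2-\eta-p\cdot\nabla_p)\hat R_1(p)$ in momentum space.*
4. *As $k\to0$, $\nu_k$ converges in law to the critical Ising field. No $\nu_k$ is Gaussian, so the fixed point is non-Gaussian.*

*Proof.* Statement 1 is Theorem 6.1 together with Corollary 6.3.

On the sphere we may differentiate under the expectation. Use a partition of unity on $S$ with supports of bounded size and overlap which agrees with $(\chi_j)$ within distance $\sqrt N$ of $o$. Put $h_j=\frac12(\sigma,\chi_j\,\partial_kR_k\,\sigma)$. Then
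$$\partial_k\log\nu_{k,N}(e^{\sigma(J)})=-\sum_j\frac{\operatorname{Cov}_{\nu_{k,N}}(\cosh\sigma(J),h_j)}{\nu_{k,N}(\cosh\sigma(J))}.$$
By Theorem 6.1, each term converges as $N\to\infty$. The terms decay exponentially in the distance from the support of $J$, uniformly in $N$ and locally uniformly in $k$.

Integrate in $k$ and let $N\to\infty$. The limiting terms are continuous in $k$, because the $\nu_k$ are dilates of one measure. So the identity also holds in differential form for $\nu_k$.

Under the measure tilted by $e^{\sigma(J)}$, the second moment of $\sigma$ is $D_J^2W_k+\phi\otimes\phi$, where $\phi=D_JW_k$. Since $\phi\in\mathcal S$, its contribution is absolutely summable by itself. We obtain
$$\partial_kW_k(J)=-\tfrac12\operatorname{Tr}\big\{\partial_kR_k\,[D_J^2W_k-D_0^2W_k]\big\}-\tfrac12(\phi,\partial_kR_k\,\phi), \tag{15}$$
with an absolutely convergent trace.

Put $J_k=k^{-15/8}J(\cdot/k)$ and $\phi_k=k^{-1/8}\phi(\cdot/k)$. Scaling gives
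$$W_k(J)=W_1(J_k),\qquad W_k^c(\phi)=W_1^c(\phi_k),\qquad(\phi,R_k\phi)=(\phi_k,R_1\phi_k).$$
Hence $\Gamma_k(\phi)=\Gamma_*(\phi_k)$.

The curve $k\mapsto\phi_k$ is smooth in $\mathcal S$. At a value of $k$ for which $\phi=D_JW_k$, we have $\phi_k=D_{J_k}W_1$. So Lemma 7.1 applies, and since $\phi_k(J_k)$ does not depend on $k$,
$$\partial_kW_k^c(\phi)=(\partial_k\phi_k)(J_k)=-\phi_k(\partial_kJ_k)=-\partial_kW_k(J).$$
Inserting (15) and subtracting $\frac12(\phi,\partial_kR_k\phi)$ proves statement 2. Evaluating at $k=1$, where $\partial_k\phi_k=-(\frac18+x\cdot\nabla)\phi$, proves statement 3.

As $k\to0$, the restriction of $\nu_k$ to a fixed square is a dilate of the restriction of $\nu$ to a shrinking square. The law $P$ is dilation invariant, so Lemma 6.2 gives $\nu_k\to P$. If one $\nu_k$ were Gaussian, all of them would be, and so would their limit $P$. This proves statement 4. ∎

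**Remark 7.3.** The small parameter $\varepsilon$ is the amplitude of the regulator relative to the normalisation of the Ising field. It is not a coupling constant: for every admissible $r$ and $\varepsilon$, the theory obtained at $k=0$ is the same strongly interacting one.

Several questions remain open. Our proof does not cover regulators of large amplitude or with long tails in position space, such as Litim's. It does not determine the spectrum of the linearised flow, nor show that the flow of a critical $\phi^4$ action converges to $\Gamma_*$. It also relies on the free fermion structure of the Ising field, and so says nothing about three dimensions.
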